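# A Fully Dynamic Approximation Scheme for Facility Location, k-Median and k-Means in Low Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study facility location, $k$-median and $k$-means under insertions and deletions of clients. Known algorithms that maintain a solution with fast updates lose a constant factor in cost, even in the plane. We show that this loss is unnecessary in low dimensions. For every $\varepsilon>0$, in Euclidean space of fixed dimension and in any fixed metric of bounded doubling dimension, we give a deterministic algorithm that maintains a $(1+\varepsilon)$-approximate set of facilities. Its update time, and the number of facilities it opens or closes per update, are polylogarithmic in the aspect ratio in the worst case. Neither depends on $k$ or on the number of clients. Opening costs may be non-uniform, and the bound $k$ is never exceeded.

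## 1 Introduction

Facility location, $k$-median and $k$-means are the standard formulations of center-based clustering. When the data changes over time, one wants a solution that is cheap, that changes little after each update, and that can be updated quickly. Bhattacharya, Lattanzi and Parotsidis [1] addressed all three goals for facility location with $m$ facilities in a general metric. They obtained an $O(1)$-approximation with $O(\log m)$ amortized recourse and $\tilde O(m)$ amortized update time.

In general metrics, a constant loss in quality is unavoidable under standard complexity assumptions [2], and $k$-median requires $\Omega(k)$ time per update [3]. Neither obstacle applies in low dimensions, where all three problems have static approximation schemes running in near-linear time [4]. The natural target there is a $(1+\varepsilon)$-approximation with polylogarithmic update time and recourse. This paper reaches that target.

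**Problem definition.** Let $(X,d)$ be a finite metric space whose nonzero distances lie in $[1,\Delta]$, where $\Delta\ge2$. We assume that it has doubling dimension $\kappa$: every ball can be covered by $2^\kappa$ balls of half the radius. The input consists of a multiset $D$ of *clients* in $X$ and an *opening cost* $f(x)\in[0,\infty]$ for each $x\in X$. Points of finite cost are *facilities*. Fix an integer $k\ge1$ and an exponent $z\in\{1,2\}$. A nonempty set $S$ of at most $k$ facilities is *feasible*, and
$$\mathrm{cost}(S)=f(S)+\sum_{x\in D}d(x,S)^z,\qquad\text{where } f(S)=\sum_{s\in S}f(s).$$
Let $\mathrm{OPT}$ be the minimum cost of a feasible set. Facility location is the case $z=1$, $k=|X|$. Costs in $\{0,\infty\}$ give $k$-median ($z=1$) and $k$-means ($z=2$).

Initially $D$ is empty and all points have the same cost, possibly $\infty$. An *update* changes the number of clients, or the opening cost, at one point. Its *recourse* is the number of facilities that the algorithm opens or closes in response. Arithmetic operations and distance evaluations take unit time. Approximation guarantees refer to times at which there is at least one client and one facility.

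**Theorem 1.** *For every $\varepsilon>0$ there is a deterministic algorithm that explicitly maintains a feasible set of cost at most $(1+\varepsilon)\mathrm{OPT}$, with worst-case update time $O(\log^6\Delta)$ and worst-case recourse $O(\log^5\Delta)$. The hidden constants depend only on $\varepsilon$ and $\kappa$. A general space $X$ is preprocessed once, in near-linear time. A Euclidean grid needs only polylogarithmic initialization.*

The theorem also covers clients on an integer grid in $\mathbb R^p$ with centers allowed anywhere at a common cost. Take $X$ to be the grid refined by a factor $\lceil\sqrt p/\varepsilon\rceil$. Round each optimal center to $X$, coordinate by coordinate, towards its nearest integer point. It moves by at most $\varepsilon$ and gets no farther from that point. All other integer points were at distance at least $1/2$, so the cost grows by a factor of at most $(1+2\varepsilon)^z$.

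To our knowledge, no earlier algorithm maintains a $(1+\varepsilon)$-approximate solution to any of the three problems in polylogarithmic update time, even in the plane and even with randomization and amortization.

The result has two limitations. First, our recourse counts facilities only, as is usual for $k$-median, whereas [1] also counts client reassignments. For $k$-median these cannot be kept small: with $k=2$ and two heavy locations, inserting and deleting one distant client reassigns half of the clients each time. Second, the hidden constants are very large, and we make no claim of practicality.

**Our Technique.** Static approximation schemes use dynamic programs whose tables are indexed by the number of centers. These tables are too large to update, and their optimal solutions need not be stable. We replace the dynamic program by a sum of *independent constant-size subproblems*, coupled only by the budget $k$. An exact optimum of such a problem can be maintained with $O(1)$ changes per modified subproblem. The reduction depends on a hierarchical partition, and we show that one member of a fixed constant-size family of partitions is always accurate. The accurate member may change at every update. We therefore give a stable way of merging several solutions into one that is nearly as cheap as the best of them.

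Several ingredients have earlier sources. Moving badly cut clients to a constant-factor solution, and paying for extra centers by discarding spare optimal ones, are ideas of Cohen-Addad, Feldmann and Saulpic [4]. Our constant-factor solution is a local variant of the algorithms of Mettu and Plaxton [5], and its facility location part is close to [6]. The thinning and bundling of centers in the merge adapt the local search analysis of [7]. We also use shifting [8], a greedy carving in the spirit of partition oracles [9], and the zero-sum argument behind proximity bounds for integer programs [10].

**Related Works.**

*Static approximation schemes.* The first Euclidean schemes for $k$-median and facility location appear in [11, 12]. Local search gives a scheme for $k$-means [7, 13], and [4] gives randomized near-linear schemes in doubling metrics.

*Dynamic facility location.* General metrics are treated in [1, 14, 15]. The closest work to ours is by Goranci, Henzinger and Leniowski [6], who maintain an $O(1)$-approximation in polylogarithmic time in doubling metrics. For uniform costs in the plane, the optimal *value* can be estimated within $1+\varepsilon$ in a dynamic stream [16].

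*Dynamic $k$-median and $k$-means.* In general metrics, Bhattacharya, Costa and Farokhnejad [17] obtain an $O(1)$-approximation with $\tilde O(k)$ amortized time and polylogarithmic recourse. Fan [18] gives worst-case bounds. For Euclidean $k$-means in any dimension, [19] obtains a $\mathrm{poly}(1/\varepsilon)$-approximation in $\tilde O(k^\varepsilon)$ time. Dynamic coresets [20] preserve costs within $1+\varepsilon$, but one must still solve an instance with at least $k$ points to obtain centers. A $(1+\varepsilon)$-approximation with small recourse is known when there are only insertions [21].

## 2 Our Dynamic Algorithm

Section 2.1 explains the ideas, and Section 2.2 introduces our tools. Section 2.3 specifies the algorithm. Sections 2.4 and 2.5 bound its cost, update time and recourse.

Throughout, $C$ denotes a constant that depends only on $\kappa$ and may change from line to line. We write $a\lesssim b$ for $a\le Cb$. Constants in $O(\cdot)$ may also depend on $\varepsilon$. We fix a small parameter $\eta\le1/200$, which will be $\varepsilon/C$.

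### 2.1 An Informal Overview of Our Algorithm

Partition $X$ hierarchically, with a very large constant ratio between consecutive scales. Every cluster then has $O(1)$ children. For most pairs of points, the children of their lowest common cluster are tiny compared with their distance, so these children can be treated as points.

A solution can be described from the top down: each cluster that contains a center says which of its children contain one. Suppose we require *every* cluster to make this choice, and to pay for it, as though it contained a center. A cluster without a center then makes a fictitious payment. That payment is negligible, because its clients already travel a much longer distance at a higher level. The choices of different clusters are now independent, except that a cluster choosing $j$ children uses $j-1$ units of the budget.

This fails for pairs separated at a scale much larger than their distance. We repair such pairs using a constant-factor solution. The algorithm is thus a pipeline of four stages:

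1. Maintain a constant-factor solution $L$.
2. For each hierarchy in a fixed family, move the clients that it separates badly from $L$.
3. For each hierarchy, solve the decoupled problem exactly.
4. Merge the resulting solutions, choosing among them region by region.

### 2.2 Nets, Tiles and Hierarchies

The four lemmas in this section are proved in Appendix A.

**Nets.** Let $q=1024$ and $r_\ell=q^{\ell-1}$. Fix sets $X=N_0\supseteq N_1\supseteq\cdots$ with two properties. Every point of $N_{\ell-1}$ has a *parent* in $N_\ell$ within distance $r_\ell$, and points of $N_\ell$ are their own parents. Distinct points of $N_\ell$ are at least $\gamma r_\ell$ apart, where $\gamma\in(0,1]$ depends only on $\kappa$. Let $h=O(\log\Delta)$ be the first level with $\gamma r_h>\Delta$, so that $|N_h|=1$.

Levels $0,\dots,h$ form a tree. A *node* $v$ has a level $\ell(v)$, a center $c_v\in N_{\ell(v)}$ and a scale $r_v=r_{\ell(v)}$. Its *cell* $X(v)$ is the set of leaves below it, and lies within distance $2r_v$ of $c_v$.

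Let $\Gamma_t(v)$ be the set of nodes of level $\ell(v)$ whose centers are within $tr_v$ of $c_v$. Let $X_t(v)$ be the union of their cells. Writing $B(\cdot,\cdot)$ for closed balls, for $t\ge3$ we have
$$B(c_v,(t-2)r_v)\subseteq X_t(v)\subseteq B(c_v,(t+2)r_v),\qquad X_t(v)\subseteq X_t(\mathrm{parent}(v)).\tag{1}$$
By the doubling property, some $b\lesssim1$ bounds both $|\Gamma_{100}(v)|$ and the number of children of $v$. For a leaf, $\Gamma_{100}(v)=\{v\}$. We color the nodes with colors $1,\dots,\chi$, where $\chi\lesssim1$, so that $v$ differs in color from every other node of $\Gamma_{100}(v)$.

We need $O(1)$-time access to parents, children, colors, and $\Gamma_t(v)$ for constant $t$. Standard net constructions provide this after near-linear preprocessing [22]. For a grid we use nested subgrids, colored by the residues of their coordinates.

For $Y\subseteq X$, let $w(Y)$ be the number of clients in $Y$, and let $\phi(Y)=\min_{y\in Y}f(y)$. Put $w(v)=w(X(v))$. The *value* of a node is $\mathrm{val}(v)=r_v^z\,w(v)$.

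**Selection.** Suppose some nodes are *marked*, and the parent of every marked node is marked. A marked node $v$ is *selected* if $\Gamma_{100}(v)$ contains no marked node of smaller color and no node with a marked child. In particular, every marked leaf is selected.

**Lemma 1.** *(a) For every marked $v$ there is a selected $u$ with $\ell(u)\le\ell(v)$ and $d(c_u,c_v)\lesssim r_v$. (b) Distinct selected nodes $u,v$ satisfy $d(c_u,c_v)>98\max(r_u,r_v)$.*

**Tiles.** Let $S_1,\dots,S_M\subseteq X$, let $0<\theta\le1/200$ be a *precision*, and put $\rho(x)=\max_i d(x,S_i)$. Each cell that meets $S_i$ has an *$i$-representative*, namely its first point of $S_i$ in a fixed order. A node $v$ is *close* if $X_{1/\theta}(v)$ meets every $S_i$. A *tile* is a node whose parent is close, and which is itself either a leaf or not close. We identify a tile with its cell. For a tile $v$, let $n_i(v)$ be the point nearest to $c_v$ among the $i$-representatives of cells of level $\ell(v)$.

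**Lemma 2.** *If all $S_i$ are nonempty, the tiles partition $X$. For every point $x$ of a tile $v$:*

- *(a) $\rho(x)\le2qr_v/\theta$.*
- *(b) If $v$ is not a leaf, then $r_v\le2\theta\rho(x)$. In all cases, the tile has diameter at most $8\theta\rho(x)$.*
- *(c) $d(x,n_i(v))\le d(x,S_i)+16\theta\rho(x)$ for all $i$.*

**Hierarchies.** Given integers $g,J$, we define one hierarchy for each pair $a\in\{1,\dots,g\}$, $\beta\in\{1,\dots,J\}$. Its *cut levels* are $a,a+g,a+2g,\dots$, up to the first one that is at least $h$. The bottom layer consists of the points of $X$, as clusters of *radius* $0$. At a cut level $\ell$, each cluster of the preceding layer, with center $c$, joins the point $u\in N_\ell$ that minimizes the *score*
$$d(c,u)+\beta\cdot\mathrm{color}(u)\cdot\frac{\gamma r_\ell}{2\chi J}.$$
Ties are broken in a fixed order. The clusters that join $u$ are the children of a new cluster with center $u$.

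The second term is at most $\gamma r_\ell/2$. Hence each $u\in N_\ell$ joins itself, and each center joins a point within $2.5r_\ell$. A cluster at cut level $\ell$ therefore lies within $3r_\ell$ of its center. We call $3r_\ell$ its radius.

**Lemma 3.** *For every integer $t\ge1$ and every $\delta>0$ there are $g,J$, depending only on $t,\delta,\kappa$, with the following property. Let $\ell\le h$ and $d(x,y)\le r_\ell$. In all but a $\delta$ fraction of the hierarchies, no cut level lies in $[\ell-t,\ell+t]$, and $x,y$ share a cluster at the first cut level above $\ell$.*

**Allocation problems.** An *allocation problem* consists of an integer budget $K$ and a collection of *blocks*. Each block has at most $Z$ *options*, each with a price and an integer size in $[0,Z]$. We must choose one option per block, with total size at most $K$ and minimum total price.

**Lemma 4.** *Let $Z=O(1)$. Suppose blocks are inserted and deleted, the problem stays feasible, and at most $N$ blocks are present. Then an optimal choice can be maintained in $O(\log N)$ worst-case time per operation, changing the options of at most $2Z$ other blocks.*

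### 2.3 Description of Our Dynamic Algorithm

We describe what each stage maintains. Section 2.5 explains how an update passes through the stages.

**Stage 1: a constant-factor solution.** We build a set $L_f$ that ignores $k$ and a set $L_k$ that ignores opening costs, and then combine them.

Mark the root, and mark every $v$ with $w(X_{10}(v))>0$ and $r_v^z\,w(X_{10}(v))\ge\phi(X_{10}(v))$. By (1), parents of marked nodes are marked. The set $L_f$ consists of one cheapest facility of $X_{10}(v)$ for each selected $v$.

Let $\alpha=2b^2q^z$. A node $v$ is a *peak* if $w(v)>0$ and $w(u)\le\alpha w(v)$ for all $u\in\Gamma_{100}(v)$. Process the peaks in order of color, and make $v$ a *leader* unless $\Gamma_{30}(v)$ already contains one. The *successor* of a non-leaf leader $v$ is the leader $u$ of level $\ell(v)-1$ with $d(c_u,c_v)\le2r_v$ that maximizes $w(u)$.

Lemma 6 shows that successors exist and split the leaders into disjoint *chains*, each running from a *head* down to a leaf. Choose the $k$ chains whose heads have the largest values, or all chains if there are fewer. The set $L_k$ consists of their leaves.

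Finally, form the tiles of the single set $L_f$ with precision $1/200$. Let $L$ consist of $n_1(v)$ for every tile $v$ that meets $L_k$.

**Stage 2: moving clients.** Let $\mathcal H$ be the family of Lemma 3 with $q^t\ge3/\eta$ and $\delta=\eta^2$. Stages 2 and 3 run separately for each $H\in\mathcal H$.

For $x\ne y$, let $\tau(x,y)$ be the radius of the children of their lowest common cluster in $H$. Put $\tau(x,x)=0$. The pair $(x,y)$ is *good* if $\tau(x,y)\le\eta\,d(x,y)$, and *bad* otherwise.

Form the tiles of the single set $L$ with precision $\eta$. A client $x$ in a tile $v$ moves to $x'=c_v$ if $(c_v,n_1(v))$ is good, and to $x'=n_1(v)$ otherwise. Let $w'$ count the moved clients, and let $\mathrm{cost}'$ be the objective for them.

**Stage 3: the decoupled problem.** For distinct children $Q,Q'$ of a cluster $P$, let $d_P(Q,Q')$ be the distance between their centers plus their two radii. This is at least the distance from any point of $Q$ to any point of $Q'$. Put $d_P(Q,Q)=0$.

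Every non-leaf cluster $P$ that contains a facility is a block. An option is a nonempty set $A$ of children of $P$, each containing a facility. Its size is $|A|-1$ and its price is
$$\Psi_P(A)=\sum_{Q\in A}\phi(Q)-\phi(P)+\sum_{Q\text{ child of }P}w'(Q)\min_{Q'\in A}d_P(Q,Q')^z.$$
We maintain an optimal choice $(A_P)$ for the budget $k-1$.

Call the first member of $A_P$, in a fixed order, *primary*. Start a path at the root and at every non-primary member of every $A_P$. Each path follows primary children down to a leaf. The set $S_H$ consists of these leaves.

**Stage 4: merging.** Write the sets $S_H$ as $S_1,\dots,S_M$, and form their tiles with precision $\theta=\eta/M$.

*Atoms.* Mark $v$ if $X_{10}(v)$ meets every $S_i$. For each selected $v$, the tiles meeting $X_{10}(v)$ form a *bundle* with *home* $v$. Bundles are disjoint (Lemma 10). An *atom* is either a bundle, or a tile that belongs to no bundle and meets some $S_i$. Such a tile is its own home. To give an atom the *index* $i$ means to open the $i$-representatives of its tiles.

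*Edges.* Fix an integer $t_0$ with $q^{t_0}\ge1/\theta$. Each tile $v$ with $w(v)>0$ defines an *edge* $E(v)$, which is a set of at most $M$ atoms. For each $i$, it includes the atom containing $n_i(v)$, unless the tile of $n_i(v)$ has level below $\ell(v)-t_0$. Put $p_i(v)=w(v)\,d(c_v,n_i(v))^z$. The *weight* of the edge is $\max_ip_i(v)$. Empty edges are discarded.

*Parts.* Take a second family from Lemma 3, with $\delta=\theta^2/(2M^2)$ and with $t$ equal to the constant $t_1$ of Lemma 10. Each of its hierarchies divides the atoms into *classes*. The class of an atom with home $u$ is given by the cluster containing $c_u$ at the first cut level that is at least $\ell(u)$.

We perform one round for each hierarchy. An edge is *live* if none of its atoms has been put into a part. For a class $Y$ of the current hierarchy, let $\mathrm{in}(Y)$ be the weight of the live edges contained in $Y$. Let $\mathrm{out}(Y)$ be the weight of the other live edges that meet $Y$. Both are measured at the start of the round.

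If $\mathrm{out}(Y)\le\theta\cdot\mathrm{in}(Y)$, we *accept* $Y$. Its remaining atoms become a *part*, and the live edges contained in $Y$ are *settled* in that part. After the last round, every remaining atom becomes a part by itself.

*Output.* Each part is a block with $M$ options. Option $i$ gives all its atoms the index $i$. Its size is the number of facilities this opens. Its price is their opening cost plus the sum of $p_i(v)$ over the edges $E(v)$ settled in the part. We maintain an optimal choice for the budget $k$, and output the set $S$ of facilities that it opens.

### 2.4 Analysis of Our Dynamic Algorithm

The following theorems are proved in Appendices B, C and D.

**Theorem 2.** *The set $L$ is feasible, and $\mathrm{cost}(L)\lesssim\mathrm{OPT}$.*

**Theorem 3.** *Every $S_H$ is feasible and has $\mathrm{cost}(S_H)\lesssim\mathrm{OPT}$. At least one has $\mathrm{cost}(S_H)\le(1+C\eta)\mathrm{OPT}$.*

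**Theorem 4.** *The output $S$ is feasible, and $\mathrm{cost}(S)\le\min_i\mathrm{cost}(S_i)+C\theta\sum_i\mathrm{cost}(S_i)$.*

Since $\theta=\eta/M$, Theorems 3 and 4 give $\mathrm{cost}(S)\le(1+C\eta)\mathrm{OPT}$. Taking $\eta$ to be a small enough multiple of $\varepsilon$ proves the approximation guarantee of Theorem 1.

### 2.5 Implementation in $O(\log^6\Delta)$ Worst-Case Update Time

Call a node $u$ *adjacent* to $v$ if their levels differ by $O(1)$ and $d(c_u,c_v)=O(r_v)$. Each node has $O(1)$ adjacent nodes. A *table* stores $O(1)$ words per node. It is *local* if the entry of $v$ can be computed in $O(h)$ time from the fixed geometry and from entries at adjacent nodes. Those entries must belong to earlier tables or to lower levels of the same table. A leaf may also read the input at its own point.

In a sequence of $O(1)$ local tables, the entry of $v$ depends only on the input within distance $O(r_v)$ of $c_v$. This follows by induction over the tables, since the distances accumulated through lower levels form a geometric series. Changing the input at one point therefore affects $O(1)$ entries per level. We recompute these $O(h)$ entries table by table, from the bottom up.

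We store only entries that differ from their trivial values for the empty input, in balanced search trees. As $\log|X|=O(h)$, an access takes $O(h)$ time. A set defined as a union of table entries is kept with reference counts.

Client counts, cheapest facilities and representatives are local, since each is computed from the children of a node. Marks, selected nodes, peaks, successors, heads, the leaves of chains, and tiles are local by their definitions. Leaders need one local table per color. The points $n_i(v)$ are local by Lemma 2(a). If one of the sets defining the tiles is empty, there are simply no tiles.

*Stage 1.* An update changes $O(h)$ points of $L_f$ and $O(h)$ heads, counting changes to their values and leaves. We keep the heads sorted by value, so $L_k$ changes in $O(h)$ points. Hence $L$ changes in $O(h^2)$ points.

*Stage 2.* These changes affect $O(h^3)$ tiles. Goodness is tested in $O(h)$ time by walking up $H$. The clients of a tile move together, so $w'$ changes at $O(h^3)$ points.

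*Stage 3.* A change of $w'$ or $f$ at a point affects only its $O(h)$ ancestors in $H$. A block with $w'(P)=0$ takes a single cheapest child. This has size and price zero and is always optimal, so only the other blocks are given to Lemma 4. In total, $O(h^4)$ sets $A_P$ change. Changing $A_P$ affects only the path through $P$, if there is one, and the paths starting at children of $P$. We retrace them with $O(h)$ accesses. Thus $S_H$ changes in $O(h^4)$ points, in time $O(h^6)$.

*Stage 4.* Atoms and edges are local by Lemma 10. The homes of the atoms in a class are mutually adjacent. So each of the $O(1)$ rounds is local, and each part contains $O(1)$ tiles. It follows that $O(h^5)$ blocks change. We first delete all outdated blocks and then insert the new ones. Each intermediate problem is a subcollection of a feasible problem, and so is feasible. By Lemma 4, the output changes in $O(h^5)$ facilities, in time $O(h^6)$.

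This completes the proof of Theorem 1.

## A Proofs of Lemmas 1–4

**Proof of Lemma 1.** (a) From a marked node $u$ that is not selected, move to a marked node of smaller color in $\Gamma_{100}(u)$, or to a marked child of a node in $\Gamma_{100}(u)$. The move has length at most $101r_u$, and at most $\chi$ moves start at each level. So the walk from $v$ reaches a selected node after total length $\lesssim r_v$.

(b) Suppose $\ell(u)\le\ell(v)$, and let $\bar u$ be the ancestor of $u$ at level $\ell(v)$. Then $\bar u\notin\Gamma_{100}(v)$. Otherwise, either $\bar u$ has a marked child, or $\bar u=u$ and whichever of $u,v$ has the larger color is not selected. Now use $d(c_u,c_{\bar u})\le2r_v$. ∎

**Proof of Lemma 2.** The root is close, and by (1) parents of close nodes are close. So each root-to-leaf path contains exactly one tile.

Since the parent of $v$ is close, (1) gives $\rho(x)\le(1/\theta+4)qr_v$, which proves (a). If $v$ is not a leaf, it is not close, so $\rho(x)\ge(1/\theta-4)r_v$. Its diameter is at most $4r_v$, and a leaf has diameter zero. This proves (b).

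For a leaf, $n_i(v)$ is an exact nearest point. Otherwise, the point of $S_i$ nearest to $x$ is within $4r_v$ of an $i$-representative of level $\ell(v)$. Thus $d(c_v,n_i(v))\le d(x,S_i)+6r_v$, and $d(x,n_i(v))\le d(x,S_i)+8r_v$. Part (c) now follows from (b). ∎

**Proof of Lemma 3.** Choose $a$ and $\beta$ uniformly at random. Let $t'\ge t$ be an integer with $q^{t'}\ge J$. The probability that a cut level lies in $[\ell-t',\ell+t']$ is at most $(2t'+1)/g$. Fix an $a$ for which none does, and let $\ell'$ be the first cut level above $\ell$.

Whatever $\beta$ is, the clusters of $x$ and $y$ in the layer preceding $\ell'$ have centers within $2r_\ell$ of $x$. Suppose they join different points $u,u'\in N_{\ell'}$. Both lie within $3r_{\ell'}$ of $x$, so they have different colors. The difference of their scores is a $2$-Lipschitz function of $c$, nonpositive at one center and nonnegative at the other. At $x$, its absolute value is therefore at most $4r_\ell\le4r_{\ell'}/J$.

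As a function of $\beta$, this difference is affine, with slope at least $\gamma r_{\ell'}/(2\chi J)$ in absolute value. So each pair $u,u'$ accounts for $\lesssim1$ values of $\beta$, and there are $\lesssim1$ pairs. The total failure probability is at most $C/J+(2t'+1)/g$. Choose $J$, and then $g$, large enough. ∎

**Proof of Lemma 4.** For the analysis, add $K$ dummy blocks with free options of sizes $0$ and $1$, and require total size exactly $K$. After an insertion or deletion, take a new optimum that differs from the old one in as few common blocks as possible. List the size differences of the blocks where they differ. Each difference lies in $[-Z,Z]$, and so does their sum.

No nonempty sublist sums to zero. Otherwise we could exchange the options of those blocks between the two solutions. Both would remain feasible and the sum of their prices would be unchanged. Both would thus remain optimal, contradicting minimality.

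Order the list by taking a positive term when the running sum is nonpositive, and a negative term otherwise. If the required sign is unavailable, the remaining terms move the sum monotonically to its final value. All prefix sums, including the empty one, lie in $[-Z,Z]$ and are distinct. So the list has at most $2Z$ terms.

To find the new optimum, keep a search tree for each $j\in[-Z,Z]$. It orders the blocks by the smallest price change among their options that change the size by $j$. Some optimal modification uses, for each $j$, only blocks among the first $2Z$ of tree $j$, because a later block can be replaced by an unused earlier one. Exhaustive search over these blocks, and over the options of an inserted block, takes $O(1)$ time. We then perform $O(1)$ tree updates. ∎

## B Proof of Theorem 2

Fix an optimal solution $S^*$. Call $v$ *exposed* if $d(c_v,S^*)>4r_v$. Every exposed ancestor $v$ of a client $x$ has $r_v<d(x,S^*)$. Summing a geometric series for each client gives
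$$\sum_{v\text{ exposed}}\mathrm{val}(v)\lesssim\mathrm{OPT}.\tag{2}$$

**Lemma 5.** $\mathrm{cost}(L_f)\lesssim\mathrm{OPT}$.

*Proof.* Let $U$ be the total value of the unmarked nodes. We first show that $U\lesssim\mathrm{OPT}$. Assign each unmarked, unexposed node $u$ with $w(u)>0$ to some $s\in S^*$ within $4r_u$ of $c_u$. Let $v$ be a highest node assigned to $s$. Since $s\in X_{10}(v)$ and $v$ is unmarked, $r_v^z\,w(X_{10}(v))<f(s)$. The cells of all nodes assigned to $s$ lie in $X_{10}(v)$. Summing over levels, their total value is at most $2f(s)$. Together with (2), this bounds $U$.

A client whose leaf is marked belongs to $L_f$. Any other client has a highest unmarked ancestor $v$. By Lemma 1(a), applied to the parent of $v$, it is within $Cr_v$ of $L_f$. So the connection cost is $\lesssim U$.

It remains to bound the opening costs. A facility opened for the root costs at most $\mathrm{OPT}$. A facility opened for a leaf $x$ has $f(x)\le w(\{x\})$. Either $x\in S^*$, or each client at $x$ pays at least $1$ in $S^*$, so these facilities cost at most $\mathrm{OPT}$ in total. For any other selected $v$, the cost is at most $r_v^z\,w(X_{10}(v))$. This is $q^z$ times the total value of the children of the nodes in $\Gamma_{10}(v)$. These children are unmarked, and each is counted for at most $b$ nodes $v$. The total is $\lesssim U$. ∎

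**Lemma 6.** *Every non-leaf leader $v$ has a successor $u$, and $w(u)\ge w(v)/(\alpha b)$. No node is the successor of two leaders. The leaf of a chain is within $3r_v$ of $c_v$ for every $v$ on the chain. The total value of a chain is at most $2\alpha$ times the value of its head.*

*Proof.* The heaviest child $v_0$ of $v$ has $w(v_0)\ge w(v)/b$. If it is not a peak, some $v_1\in\Gamma_{100}(v_0)$ has $w(v_1)>\alpha w(v)/b$. If $v_1$ is not a peak either, some $v_2\in\Gamma_{100}(v_1)$ has $w(v_2)>\alpha^2w(v)/b\ge\alpha w(v)$. But the parent of $v_2$ lies in $\Gamma_3(v)$, which contradicts that $v$ is a peak.

So $v_0$ or $v_1$ is a peak, and there is a leader within $30r_v/q$ of it. That leader is itself a peak, so it has at least $w(v)/(\alpha b)$ clients. Its center is within $(1+130/q)r_v\le2r_v$ of $c_v$. This proves the first claim.

The second claim holds because leaders of level $\ell$ are more than $30r_\ell$ apart. By a geometric series, all later centers on the chain of $v$ are within $3r_v$ of $c_v$. Each later node thus descends from a node of $\Gamma_5(v)$, and has at most $\alpha w(v)$ clients. Summing over levels proves the last claim. ∎

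Let $T$ be the total value of the heads of the chains that are not chosen.

**Lemma 7.** $\sum_{x\in D}d(x,L_k)^z\lesssim T$.

*Proof.* Call $v$ *far* if $d(c_v,L_k)>200r_v$, and let $V$ be the total value of the far nodes. The root is not far, while the leaf of any client $x\notin L_k$ is. If $v$ is the highest far ancestor of $x$, then $d(x,L_k)\le202qr_v$. It therefore suffices to show $V\lesssim T$.

Let $v$ be a far node with $w(v)>0$ that is not a peak. It is not a leaf, and some $u\in\Gamma_{100}(v)$ has $w(u)>\alpha w(v)$. The heaviest child $u'$ of $u$ has its center more than $99r_v$ from $L_k$, so it is far. Moreover,
$$\mathrm{val}(u')\ge\frac{\alpha}{bq^z}\mathrm{val}(v)=2b\cdot\mathrm{val}(v).$$
Each $u'$ arises from at most $b$ nodes $v$. Hence the far nodes that are not peaks contribute at most $V/2$.

If $v$ is a far peak, some leader $u\in\Gamma_{30}(v)$ has $\mathrm{val}(u)\ge\mathrm{val}(v)/\alpha$. The leaf of its chain is within $33r_v$ of $c_v$, so that chain is not chosen. Each $u$ arises from at most $b$ nodes $v$. Lemma 6 now gives $V/2\le2\alpha^2bT$. ∎

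**Lemma 8.** $T\lesssim\mathrm{OPT}$.

*Proof.* It suffices to find at most $k$ heads such that all the other heads have total value $\lesssim\mathrm{OPT}$. Consider a chain with head $v$ and leaf $e$. If $d(e,S^*)>7r_v$, then $v$ is exposed, and (2) accounts for it. Otherwise, assign the chain to the point $s\in S^*$ nearest to $e$. In that case $d(c_v,s)\le10r_v$.

The heads $v_1,\dots,v_m$ assigned to a given $s$ have distinct levels, by the separation of leaders. List them by increasing level, and set $v_m$ aside. Fix $i<m$, and let $e$ be the leaf of the chain of $v_{i+1}$. That chain has a leader at level $\ell(v_i)$, whose center is more than $30r_{v_i}$ from $c_{v_i}$. Therefore
$$d(e,S^*)=d(e,s)>(30-10-3)r_{v_i}=17r_{v_i}.$$
Let $u$ be the lowest node on that chain with $d(e,s)\le7r_u$. Then $\ell(u)>\ell(v_i)$, and the successor $u'$ of $u$ is exposed. Since $d(c_u,s)\le10r_u$, the ancestor of $v_i$ at level $\ell(u)$ lies in $\Gamma_{100}(u)$. Hence $w(v_i)\le\alpha w(u)\le\alpha^2b\,w(u')$. As $r_{v_i}\le r_{u'}$, we get $\mathrm{val}(v_i)\lesssim\mathrm{val}(u')$.

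Different heads are charged to exposed nodes on different chains, so (2) bounds their total value. We set aside at most $|S^*|\le k$ heads. ∎

To finish, note that $L\subseteq L_f$ and $|L|\le|L_k|\le k$. By Lemma 2(c), $d(y,L)\le2d(y,L_f)$ for every $y\in L_k$. Hence $d(x,L)\le3d(x,L_k)+2d(x,L_f)$ for every client $x$. Theorem 2 follows from Lemmas 5, 7 and 8. ∎

## C Proof of Theorem 3

By the definition of $\tau$, for all points $x,y,s$,
$$\tau(x,s)\le\max\{\tau(x,y),\tau(y,s)\}.\tag{3}$$
Moreover, any fixed pair is bad in at most an $\eta^2$ fraction of $\mathcal H$. To see this for $x\neq y$, apply Lemma 3 at the lowest level $\ell$ with $r_\ell\ge d(x,y)$. When its conclusion holds, $\tau(x,y)\le3q^{-t-1}r_\ell\le\eta\,d(x,y)$.

Let $\Psi=\phi(X)+\sum_P\Psi_P(A_P)$, where $(A_P)$ is the optimal choice of Stage 3.

**Lemma 9.** *The set $S_H$ is feasible. For every feasible set $S'$,*
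$$\mathrm{cost}'(S_H)\le\Psi\le f(S')+\sum_{x\in D}\min_{s\in S'}\big(d(x',s)+12\tau(x',s)\big)^z.$$

*Proof.* There are $1+\sum_P(|A_P|-1)\le k$ paths, and they are disjoint. The opening cost of the leaf of a path equals $\phi$ of its first cluster, plus the increases of $\phi$ along the path. The increase from any block to its primary child is nonnegative. Therefore
$$f(S_H)\le\phi(X)+\sum_P\Big(\sum_{Q\in A_P}\phi(Q)-\phi(P)\Big).$$
Call a cluster *reached* if it is the root or belongs to $A_P$ for a reached $P$. Every reached cluster lies on a path, and so meets $S_H$. If the leaf $x'$ is reached, it pays nothing. Otherwise, let $Q$ be its highest unreached ancestor, with parent $P$. Then $d(x',S_H)\le\min_{Q'\in A_P}d_P(Q,Q')$. This proves the first inequality.

For the second, let each block that meets $S'$ choose its children that meet $S'$. Let every other block choose one cheapest child. The total size is $|S'|-1$, and the terms involving $\phi$ telescope to $f(S')$.

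Fix a client $x$ and a point $s\in S'$, and write $\tau=\tau(x',s)$. If $x'=s$, the client is charged nothing. Otherwise, let $P$ be their lowest common cluster. The client is charged nothing above $P$. At $P$ it is charged for a distance of at most $d(x',s)+4\tau$. At each lower ancestor, the distance is at most four times that ancestor's radius, and these distances sum to at most $8\tau$. A sum of $z$-th powers is at most the $z$-th power of the sum, which gives the bound. ∎

For a client $x$ in a tile $v$ of Stage 2, write $\bar x=c_v$ and $c(x)=n_1(v)$. Put $\Lambda_x=d(x,L)+d(x,S^*)$. None of these depends on $H$. By Theorem 2, $\sum_x\Lambda_x^z\lesssim\mathrm{OPT}$. By Lemma 2, $d(x,\bar x)\le8\eta\Lambda_x$ and $d(x,c(x))\le2\Lambda_x$. The pair $(x',c(x))$ is always good. Minkowski's inequality and Lemma 9 give
$$\mathrm{cost}(S_H)^{1/z}\le\Psi^{1/z}+\Big(\sum_{x\in D}d(x,x')^z\Big)^{1/z}.\tag{4}$$
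Taking $S'=L$ in Lemma 9 shows that $\mathrm{cost}(S_H)\lesssim\mathrm{OPT}$ for every $H$. It remains to find one accurate hierarchy.

**Making room.** Let $\psi(s)$ be the point of $L$ nearest to $s\in S^*$. For $c\in\psi(S^*)$, the point of $\psi^{-1}(c)$ nearest to $c$ is the *mate* of $c$. Call the other points of $S^*$ *spare*, and also count the $k-|S^*|$ unused slots as spares. There are $\sigma=k-|\psi(S^*)|$ spares, and at most $\sigma$ points of $L$ have no mate.

A client $x$ served by a spare $s$ is within $d(x,s)+2d(s,L)\le3\Lambda_x$ of the mate of $\psi(s)$. Charge each spare $\sum(3\Lambda_x)^z$ over its clients, and discard the $\lfloor\eta\sigma\rfloor$ spares of least charge. The resulting set $\hat S$ does not depend on $H$, and satisfies
$$|\hat S|\le k-\lfloor\eta\sigma\rfloor,\qquad\mathrm{cost}(\hat S)\le(1+C\eta)\mathrm{OPT},\qquad d(x,\hat S)\le3\Lambda_x\ \text{ for all }x\in D.$$
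Let $\hat s(y)$ be the point of $\hat S$ nearest to $y$.

**Repairing bad pairs.** Choose $H\in\mathcal H$ uniformly at random. Call $c\in L$ *broken* if $(c,\hat s(c))$ or $(c,\psi(\hat s(c)))$ is bad. This has probability at most $2\eta^2$. Obtain $S'$ from $\hat S$ by removing the mates of the broken points, and then adding all broken points.

The set $S'$ is feasible unless more than $\eta\sigma$ points without a mate are broken. By Markov's inequality, this has probability at most $2\eta$.

Every $c\in L$ has a point $s\in S'$ such that $(c,s)$ is good and $d(c,s)\le2d(c,\hat S)$. If $c$ is broken, take $s=c$. If not, take $s=\hat s(c)$ when this point is in $S'$. In the remaining case, $\hat s(c)$ was removed as a mate, so $s=\psi(\hat s(c))$ was added, and this point works.

Apply this to $c=c(x)$ and use (3). For every $H$, the term of client $x$ in Lemma 9 is $\lesssim\Lambda_x^z$.

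Call $x$ *lucky* if $(\bar x,c(x))$ and $(\bar x,\hat s(x))$ are good and $\psi(\hat s(x))$ is not broken. This fails with probability at most $4\eta^2$. A lucky client has $x'=\bar x$ and $\hat s(x)\in S'$. Its term is therefore at most
$$\big((1+12\eta)(d(x,\hat S)+8\eta\Lambda_x)\big)^z\le d(x,\hat S)^z+C\eta\Lambda_x^z.$$

The quantity
$$\sum_{c\text{ broken}}f(c)+\sum_{x\text{ unlucky}}\Lambda_x^z$$
has expectation $\lesssim\eta^2\mathrm{OPT}$. It is at most twice its expectation with probability at least $1/2$. Since $2\eta<1/2$, for some $H$ this holds and $S'$ is feasible.

For this $H$, Lemma 9 gives $\Psi\le(1+C\eta)\mathrm{OPT}$. Also $\sum_xd(x,x')^z\lesssim(\eta^z+\eta^2)\mathrm{OPT}\lesssim\eta^z\mathrm{OPT}$. Substituting in (4) proves Theorem 3. ∎

## D Proof of Theorem 4

We use the tiles of Stage 4 and the function $\rho(x)=\max_id(x,S_i)$, which is $1$-Lipschitz. Put
$$W=\sum_{x\in D}\rho(x)^z\le\sum_i\mathrm{cost}(S_i).$$

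**Lemma 10.** *Bundles are disjoint. The tiles of an atom are adjacent to its home, and the homes of the atoms of $E(v)$ are adjacent to $v$, with constants depending only on $\kappa$ and $\theta$. In particular, there is $t_1=t_1(\kappa,\theta)$ with the following property. For each edge there is a level $\ell\le h$ such that its homes have levels in $[\ell-t_1,\ell]$ and centers pairwise within $r_\ell$.*

*Proof.* Let $v$ be selected and let $x\in X_{10}(v)$. By (1), $\rho(x)\le24r_v$. So the tile of $x$ has diameter at most $192\theta r_v\le r_v$, and the bundle lies in $B(c_v,13r_v)$. Disjointness follows from Lemma 1(b).

If $v$ is a leaf, then $\rho(x)=0$ and the bundle is that leaf. Otherwise, the ancestor of $x$ at level $\ell(v)-1$ is unmarked, so $\rho(x)\ge6r_v/q$. By Lemma 2(a) and (b), the level of the tile of $x$ is within $O(1)$ of $\ell(v)$.

Now let $x$ lie in a tile $v$. By Lemma 2, $d(x,n_i(v))\le2\rho(x)=O(r_v)$, and hence $\rho(n_i(v))\le3\rho(x)$. By Lemma 2(b), the tile of $n_i(v)$ has level at most $\ell(v)+O(1)$. The definition of $E(v)$ bounds this level from below. The last claim follows by taking $\ell$ to be $\ell(v)$ plus a large enough constant, or $h$ if that is smaller. ∎

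**Lemma 11.** *Give the atoms arbitrary indices, and let $S$ be the set of opened facilities.*

- *(a) Every $x\in X$ has $d(x,S)\lesssim\rho(x)$.*
- *(b) Let $x$ be a client in a tile $v$. If all atoms of $E(v)$ have index $i$, then $d(x,S)\le d(x,S_i)+C\theta\rho(x)$. If $E(v)$ is empty, this holds for every $i$.*

*Proof.* (a) A bundle meets every $S_i$, so it contains an open facility whatever its index. If $\rho(x)=0$, the leaf $x$ is a bundle. Otherwise, the lowest ancestor $v$ of $x$ with $r_v\ge\rho(x)$ is marked, and $r_v\le q\rho(x)$. Lemma 1(a) gives a bundle lying within $C\rho(x)$ of $x$.

(b) Let $y=n_i(v)$. By Lemma 2(c), it suffices to show $d(y,S)\lesssim\theta\rho(x)$. If the tile of $y$ has level at least $\ell(v)-t_0$, its $i$-representative is open. That point is within $8\theta\rho(y)\le24\theta\rho(x)$ of $y$. Otherwise $v$ is not a leaf, and Lemma 2 gives
$$\rho(y)\le2q^{-t_0}r_v/\theta\le2r_v\le4\theta\rho(x).$$
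Apply (a) to $y$. ∎

**Lemma 12.** *The edges that are never settled have total weight $\lesssim\theta W$.*

*Proof.* By Lemma 2, the weight of $E(v)$ is within an absolute constant factor of the sum of $\rho(x)^z$ over the clients of $v$. So the total edge weight $\omega$ satisfies $\omega\lesssim W$.

An edge that stops being live during a round, without being settled, is counted in $\mathrm{out}(Y)$ for an accepted class $Y$. Each edge is counted in $\mathrm{in}(Y)$ for at most one accepted class. So these edges have total weight at most $\theta\omega$.

It remains to consider the edges that are live at the end of the last round. Call an edge *split* in a round if it lies in no single class. By Lemmas 3 and 10, each edge is split in at most an $M\delta$ fraction of the rounds. Fix a round in which the split edges weigh at most $M\delta\omega$.

An edge that stays live is either split in this round or contained in a rejected class. A rejected class has $\mathrm{in}(Y)<\mathrm{out}(Y)/\theta$, and each split edge meets at most $M$ classes. The edges that stay live therefore weigh at most
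$$(1+M/\theta)\,M\delta\omega\le\theta\omega.\qquad∎$$

Let $S_j$ be the cheapest of $S_1,\dots,S_M$. Giving every part the index $j$ opens a subset of $S_j$. Hence the allocation problem is feasible and $|S|\le k$. By Lemma 11(a), $S$ is nonempty.

By Lemma 2, for every tile $v$ and index $i$,
$$\Big|\,p_i(v)-\sum_{x\in D\cap X(v)}d(x,S_i)^z\Big|\lesssim\theta\sum_{x\in D\cap X(v)}\rho(x)^z.\tag{5}$$
We bound $\mathrm{cost}(S)$ in three pieces.

First, let $D_1$ be the clients whose edges are settled. By Lemma 11(b) and (5), the sum $f(S)+\sum_{x\in D_1}d(x,S)^z$ exceeds the optimal total price by at most $C\theta W$. That price is at most the price of using index $j$ everywhere. Using (5) again,
$$f(S)+\sum_{x\in D_1}d(x,S)^z\le f(S_j)+\sum_{x\in D_1}d(x,S_j)^z+C\theta W.$$

Second, by Lemma 11(b), a client with an empty edge pays at most $d(x,S_j)^z+C\theta\rho(x)^z$.

Third, by Lemmas 11(a) and 12, all remaining clients together pay $\lesssim\theta W$.

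Adding the three bounds gives $\mathrm{cost}(S)\le\mathrm{cost}(S_j)+C\theta W$, which proves Theorem 4. ∎
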